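\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,latexsym}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}{Problem}
\newenvironment{proof}{\noindent{\bf Proof:\ }}{\hfill$\Box$\par\medskip}

\def\CSP{{\rm CSP}}
\def\NCSP{{\rm \#CSP}}
\def\BIS{{\rm \#BIS}}
\def\SAT{{\rm \#SAT}}
\def\IMP{{\sf IMP}}
\def\pr{{\rm pr}}
\def\AP{{\rm AP}}
\def\dang#1{\langle\langle #1\rangle\rangle}
\def\bs{{\bf s}}
\def\bt{{\bf t}}
\def\bu{{\bf u}}
\def\bv{{\bf v}}
\def\bw{{\bf w}}
\def\mat#1#2#3#4{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\let\Gm=\Gamma
\let\sse=\subseteq
\let\ve=\varepsilon
\let\ov=\overline

\title{A trichotomy for approximate counting\\ in conservative constraint satisfaction}
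\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the approximation complexity of the counting constraint
satisfaction problem $\NCSP(\Gm)$ for every conservative language $\Gm$ on every
finite domain, that is, for every finite set of relations that includes the
unary ones. The problem is either solvable exactly in polynomial time, or
equivalent under approximation preserving reductions to counting independent
sets in bipartite graphs, or equivalent to $\SAT$. In the last case it is NP-hard
to approximate within an exponential factor, even on instances of bounded degree.
Such a trichotomy was known for the Boolean domain and for list colourings of
undirected graphs. For general languages on larger domains, the earlier
classification requires arbitrary unary weights and leaves its middle class
unresolved. Our criterion is decidable and depends only on the co-clone generated
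by $\Gm$. Thus, for conservative languages, approximate counting is governed by
the classical Galois correspondence between relations and polymorphisms.
\end{abstract}

\section{Introduction}

A large part of the theory of the constraint satisfaction problem (CSP) rests on
one method. A problem is specified by a constraint language, the set of relations
that may be used as constraints. One finds operations on relations that do not
change the complexity of the problem, and then studies the languages closed under
these operations. For the decision problem the operations are conjunction and
existential quantification \cite{JCG}, the closed languages are the co-clones,
and the outcome is the dichotomy theorem of Bulatov and Zhuk \cite{Bul17,Zhuk}.
The same operations can be used for exact counting \cite{BD}, which also has a
dichotomy \cite{Bul13,DR}. A major step towards the decision dichotomy was the
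classification of \emph{conservative} languages \cite{Bul11}. These contain all
unary relations, so that each variable can be given its own list of admissible
values.

Approximate counting is far less understood. Dyer, Goldberg, Greenhill and Jerrum
\cite{DGGJ} singled out three classes of problems: those that can be approximated
efficiently, those equivalent to $\SAT$, and those equivalent to $\BIS$, the
problem of counting independent sets in a bipartite graph. Dyer, Goldberg and
Jerrum \cite{DGJ} showed that every Boolean counting CSP belongs to one of them.
An obstacle on larger domains is that existential quantification forgets how many
extensions a tuple has, and the interpolation that repairs this in exact counting
does not tolerate errors. Bulatov and Hedayaty \cite{BH} proposed
max-implementation as a replacement, asked for a Galois correspondence that would
support a classification, and carried out their programme on the two-element
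domain.

Two earlier results are closest to ours. Chen et al.\ \cite{Chen}, extending the
Boolean result of \cite{BDGJM}, classified weighted languages on any finite domain
under the assumption that \emph{all nonnegative rational unary weights} are
available. Their middle class is placed between $\BIS$ and log-supermodular
counting, and is shown to be $\BIS$-equivalent for functions of arity at most two.
The weights drive their hardness proofs. They also change the answer, since they
make linear equations hard. Galanis, Goldberg and Jerrum \cite{GGJ} worked with
lists alone and obtained a trichotomy for the case in which the only other
relation is the edge relation of an undirected graph. To our knowledge, the
classification for arbitrary relations with lists has remained open.

In this paper we give that classification. For every conservative language on a
finite domain, the counting problem is solvable in polynomial time, or is
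$\BIS$-equivalent, or is $\SAT$-equivalent (Theorem~\ref{the:main}). There is no
restriction on the number or the arities of the relations, and no further class
appears. The case is determined by which relations with at most four tuples lie in
the co-clone of the language. It follows that the criterion is decidable, and that
for conservative languages existential quantification does preserve approximation
complexity.

The proof has two parts. For hardness, we show that lists allow us to replace
certain primitive positive definitions by definitions in which every tuple has
exactly one extension. This yields gadgets with two phases, which take over the
role of unary weights. For the algorithm, we show that the two-element subsets of
the domain are of two kinds. Choices of the first kind, which include those
governed by linear equations, contribute fixed factors to the count. Once they are
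removed, what remains reduces to counting the elements of a distributive lattice.

Several ideas come from earlier work. Graphs on ordered pairs of values were used
for conservative optimization by Takhanov \cite{Tak} and by Kolmogorov and
\v{Z}ivn\'y \cite{KZ}, and for counting in \cite{Chen}. Gadgets with two phases
are a standard source of hardness \cite{DFJ,Sly}. Summing out variables by means
of proportional columns follows the exact algorithms of Dyer and Richerby
\cite{DR} and of Cai, Chen and Lu \cite{CCL}. Tournament operations, and the fact
that their cyclic triples are harmless, go back to Cohen, Cooper and Jeavons
\cite{CCJ} and are also used in \cite{Chen}. We prove what we need of these in
full.

\section{Preliminaries}

Let $D$ be a finite set. A \emph{language} is a finite set $\Gm$ of relations on
$D$. It is \emph{conservative} if it contains every nonempty unary relation. An
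\emph{instance} consists of a finite set $V$ of variables and a set of
constraints, each of which requires a tuple of variables to belong to a relation
from $\Gm$. The problem $\CSP(\Gm)$ asks whether an instance has a solution, and
$\NCSP(\Gm)$ asks for the number of solutions. The \emph{degree} of an instance is
the largest number of constraints in which one variable occurs.

Tuples are written in boldface, and $\bs[x]$ is the value of $\bs\in D^V$ at $x$.
For $S\sse D^V$ and $U\sse V$, the projection of $S$ onto $U$ is $\pr_US$. The
\emph{distance} between two tuples is the number of places where they differ. We
call $S$ a \emph{solution set} if it is the set of all solutions of some instance.
If $\Gm$ is conservative, we may \emph{restrict} a variable to a subset of $D$, or
\emph{pin} it to a single value, and the result is again a solution set. This will
be used constantly.

The \emph{co-clone} $\dang\Gm$ consists of the relations definable from $\Gm$ and
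equality by conjunction and existential quantification. Equivalently, its members
are the projections of solution sets, with repeated coordinates allowed. We call
them \emph{definable}. A relation is \emph{invariant} under an operation
$f\colon D^k\to D$ if it is closed under applying $f$ coordinatewise, and $f$ is a
\emph{polymorphism} of $\Gm$ if all members of $\Gm$ are invariant under it. A
\emph{majority} operation is a ternary operation with
$m(a,a,b)=m(a,b,a)=m(b,a,a)=a$.

\begin{theorem}\label{the:known-csp}
{\rm(1) \cite{Gei,BKKR}} A relation with $k\ge1$ tuples is definable if and only
if it is invariant under all polymorphisms of $\Gm$, and if and only if it is
invariant under all those of arity $k$.

{\rm(2) \cite{Bul11}} Let $\Gm$ be conservative. If for every two-element
$B\sse D$ some polymorphism of $\Gm$ acts on $B$ as a semilattice operation, the
majority operation, or $x\oplus y\oplus z$, then $\CSP(\Gm)$ is solvable in
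polynomial time.

{\rm(3) \cite{BP,JCC}} A relation invariant under a majority operation contains
every tuple whose projections onto at most two coordinates belong to the
corresponding projections of the relation. If $\Gm$ has a majority polymorphism,
then $\CSP(\Gm)$ is solvable in polynomial time.
\end{theorem}

\section{Approximate counting and gadgets}

We use the definitions of \cite{DGGJ}. An \emph{approximation scheme} for a
counting problem receives an instance and a number $0<\ve<1$. With probability at
least $3/4$ it returns a number within a factor $e^{\ve}$ of the answer. We write
$A\le_\AP B$ if $A$ has an approximation scheme that uses an approximation scheme
for $B$ as an oracle, such that the running time and the reciprocals of the errors
requested from the oracle are polynomial in the size of the instance and $1/\ve$.
We write $A=_\AP B$ if there are reductions in both directions. Taking medians
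makes the failure probability exponentially small. When an algorithm makes
polynomially many calls, we therefore assume that all of them succeed, and stop the
algorithm if it exceeds the resulting time bound.

Let $\IMP=\{(0,0),(0,1),(1,1)\}$.

\begin{theorem}\label{the:known-counting}
{\rm(1) \cite{DGGJ,DGJ}} $\NCSP(\{\IMP\})=_\AP\BIS$.

{\rm(2) \cite{CGG}} $\BIS$ is AP-reducible to its restriction to graphs of maximum
degree $6$.

{\rm(3) \cite[Section 3]{DGGJ}} Every problem in $\#{\rm P}$ is AP-reducible to
$\SAT$, and $\SAT$ can be approximated in randomized polynomial time with an NP
oracle. Hence a problem in $\#{\rm P}$ that is NP-hard to approximate within a
factor $2$ is $\SAT$-equivalent.

{\rm(4) \cite{AK,CC}} For some $\delta_0>0$ it is NP-hard to approximate the
independence number of an $n$-vertex $3$-regular graph within an additive error
$\delta_0n$.
\end{theorem}

A \emph{gadget} is an instance with some distinct variables marked as
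\emph{terminals}. Its \emph{count function} maps an assignment of the terminals to
the number of solutions extending it. To \emph{attach} a gadget to some variables,
we add a fresh copy of it and identify its terminals with these variables. This
multiplies the number of extensions of each assignment by the count function.
Every definable relation with no two identical coordinates is the support of a
count function.

If a gadget has two terminals, each restricted to two values, its count function
is a $2\times2$ matrix. Joining two gadgets in series multiplies their matrices.
Joining them in parallel multiplies the matrices entrywise, and interchanging the
terminals transposes the matrix.

The support of a count function does not determine its complexity. The matrices
$\mat1110$ and $\mat2110$ have the same support. Placed on the edges of a graph,
the first counts independent sets, which is $\SAT$-equivalent \cite{DGGJ}. The
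second gives a problem that can be approximated in polynomial time on all graphs
\cite{LLY}. So a hardness proof cannot simply use definable relations as
constraints.

\section{The classification of conservative languages}\label{sec:main}

From now on $\Gm$ is conservative. A \emph{pair} is an ordered pair $p=(p_0,p_1)$
of distinct elements of $D$, and its \emph{reverse} is $\ov p=(p_1,p_0)$.

\begin{defin}\rm
Pairs $p$ and $q$ are \emph{linked} if there is a definable relation $R$ with
$$
\{(p_0,q_0),(p_1,q_1)\}\sse R\subsetneq\{p_0,p_1\}\times\{q_0,q_1\}.
$$
The link is \emph{strict} if $|R|=3$. Let $\equiv$ be the equivalence relation
generated by the links. A pair $p$ is
\begin{itemize}
\item \emph{directed} if $p\equiv q$ for some $q$ that takes part in a strict
link, and \emph{rigid} otherwise;
\item \emph{twisted} if it is directed and $p\equiv\ov p$;
\item \emph{affine} if, for one of the two ways of naming its elements $0$ and
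$1$, the parity relation $\{000,011,101,110\}$ is definable;
\item \emph{split} if, for one of the two ways of naming its elements $0$ and $1$,
some relation $\{(a,0),(b,1),(c,1)\}$ with distinct $a,b,c\in D$ is definable.
\end{itemize}
\end{defin}

If $p$ and $q$ are linked, so are $\ov p$ and $\ov q$. Hence all these properties
are invariant under reversal, and we apply them to two-element sets as well. Note
that a definable three-element subset of $B\times C$, where $|B|=|C|=2$, is a
strict link between suitable orderings of $B$ and $C$. In particular, it makes both
$B$ and $C$ directed.

\begin{theorem}\label{the:main}
Let $\Gm$ be a conservative language on a finite set.
\begin{enumerate}
\item If some pair is twisted, or some pair is both affine and split, then
$\NCSP(\Gm)=_\AP\SAT$. Moreover, for some $c>1$ it is NP-hard to approximate the
number of solutions of an instance with $N$ variables within a factor $c^N$.
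\item Otherwise, if some pair is directed, then $\NCSP(\Gm)=_\AP\BIS$.
\item Otherwise $\NCSP(\Gm)$ is solvable exactly in polynomial time.
\end{enumerate}
The hardness statements hold already for instances whose degree is bounded by a
constant depending on $\Gm$.
\end{theorem}

\begin{example}\rm
Let $P$ be the parity relation on $\{0,1\}$. Both languages below also contain all
nonempty unary relations.

(1) Let $D=\{0,1,2\}$, and take $P$ and $\{(0,0),(1,1),(2,1)\}$. The set $\{0,1\}$
is affine and split, so the problem is $\SAT$-equivalent.

(2) Let $D=\{0,1,*\}$, and take $R=P\cup\{(*,*,*)\}$ and
$I=\{(a,b)\mid a=*\text{ or }b\ne*\}$. Group the variables into the connected
components formed by the $R$-constraints. In a solution, each component is either
constantly $*$ or takes values in an affine space over ${\rm GF}(2)$. The
$I$-constraints are implications between these alternatives. It follows that
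$\{0,1\}$ is rigid, affine and not split, while $\{*,0\}$ and $\{*,1\}$ are
directed, not twisted and not affine. The problem is $\BIS$-equivalent. With
arbitrary unary weights it would be $\SAT$-equivalent \cite{Chen}.
\end{example}

The proof of Theorem~\ref{the:main} occupies the rest of this section.
Section~\ref{sec:implementations} contains the hardness results,
Propositions~\ref{pro:bis-hard} and~\ref{pro:sat-hard}. In Section~\ref{sec:rigid}
we compare the solutions that give a variable the two values of a rigid pair. In
Section~\ref{sec:directed} we reduce weighted instances that involve only directed
pairs to $\BIS$. Section~\ref{sec:algorithm} combines the two into a counting
algorithm, Proposition~\ref{pro:easy}.

\subsection{Some implementations}\label{sec:implementations}

The first lemma removes the unwanted multiplicities from a strict link, at the
price of moving to an equivalent pair.

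\begin{lemma}\label{lem:clean}
Let $p$ be directed. There are pairs $q,r$, with $q\equiv p$ or $q\equiv\ov p$, and
a gadget with terminals restricted to $q$ and $r$ whose matrix is $\mat1110$.
\end{lemma}

\begin{proof}
Let $K$ be the family of two-element sets that have an ordering equivalent to $p$.
Consider solution sets $S$ with variables $x,y$ such that $\pr_{x,y}S$ is a
three-element subset of $B\times C$, where $B,C\in K$. Such a solution set exists
because $p$ is directed. Choose one with $|S|$ as small as possible, and name the
elements of $B$ and $C$ so that $\pr_{x,y}S=\{00,01,10\}$. Call the projection of a
solution onto $x,y$ its \emph{type}. It suffices to show that there is only one
solution of each type.

Suppose that solutions $\bs,\bs'$ of the same type $\pi$ differ at a variable $z$.
Let $\bt,\bt'$ be any solutions of the two other types. Restricting $z$ to
$\{\bs[z],\bt[z],\bt'[z]\}$ preserves all three types. By minimality it removes no
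solution, so $\bs'[z]\in\{\bt[z],\bt'[z]\}$. In the same way
$\bs[z]\in\{\bt[z],\bt'[z]\}$. Therefore
$$
\pr_zS=\{\bs[z],\bs'[z]\}=\{\bt[z],\bt'[z]\}.
$$
Since $\bt$ and $\bt'$ were arbitrary, $z$ is constant on each of the two types
other than $\pi$.

One of these types, $\pi'$, agrees with $\pi$ in one coordinate, and by symmetry we
may assume that this coordinate is $x$. Pin $x$ to the common value. Exactly the
solutions of types $\pi$ and $\pi'$ remain. Their projection onto $y,z$ has three
elements, two from $\pi$ and one from $\pi'$. It is a strict link between $C$ and
$\pr_zS$, so $\pr_zS\in K$. This contradicts the minimality of $S$.
\end{proof}

\begin{prop}\label{pro:bis-hard}
If some pair is directed, then $\BIS$ is AP-reducible to $\NCSP(\Gm)$ on instances
of bounded degree.
\end{prop}

\begin{proof}
Take a bipartite graph of maximum degree $6$. Restrict the vertices on one side to
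$q$ and those on the other side to $r$, and attach the gadget of
Lemma~\ref{lem:clean} to every edge. The solutions are in bijection with the
independent sets. Now apply Theorem~\ref{the:known-counting}(2).
\end{proof}

\begin{prop}\label{pro:sat-hard}
Suppose that some pair is twisted, or that some pair is affine and split. Then for
some $c>1$ it is NP-hard to approximate $\NCSP(\Gm)$ within a factor $c^N$ on
instances of bounded degree with $N$ variables.
\end{prop}

\begin{proof}
We will find a constant $\kappa>1$ and a matrix $E=\mat\alpha\beta\beta\gamma$ of
positive integers, with $\theta=\beta^2/(\alpha\gamma)>1$, that have the following
property. Fix an integer $k\ge1$ and put $\tau=(\beta/\alpha)^{3k}\theta^{-k}$.
Then there are positive integers $w_0,w_1$ with
\begin{equation}\label{equ:tuning}
1\le\tau w_1/w_0\le\kappa,
\end{equation}
such that every $3$-regular graph $G$ with $n$ vertices can be turned in polynomial
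time into an instance of bounded degree, with $O(n)$ variables, that has exactly
\begin{equation}\label{equ:spin}
Z=\sum_{\sigma\colon V(G)\to\{0,1\}}\ \prod_{v\in V(G)}w_{\sigma(v)}
\prod_{uv\in E(G)}E(\sigma(u),\sigma(v))^k
\end{equation}
solutions. The degree bound and the implied constant may depend on $k$.

Let us first see why this suffices. For $i,j\in\{0,1\}$ we have
$E(i,j)=\alpha(\beta/\alpha)^{i+j}\theta^{-ij}$. Let $U=\sigma^{-1}(1)$, and let
$e(U)$ be the number of edges inside $U$. The term of (\ref{equ:spin})
corresponding to $\sigma$ equals
$$
C\,(\tau w_1/w_0)^{|U|}\,\theta^{k(|U|-e(U))},\qquad\text{where }
C=w_0^n\alpha^{3kn/2}.
$$
The maximum of $|U|-e(U)$ is the independence number $\iota$ of $G$. Hence
$$
C\theta^{k\iota}\le Z\le(2\kappa)^n\,C\theta^{k\iota}.
$$
An approximation of $Z$ within a factor $e^n$ thus gives $\iota$ within an additive
error $n(1+\ln2\kappa)/(k\ln\theta)$. For a sufficiently large constant $k$ this is
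less than $\delta_0n$, and the result follows from
Theorem~\ref{the:known-counting}(4). It remains to give the construction.

\smallskip
{\sc Case 1.} Some pair is twisted.
\smallskip

Take $q,r$ and the gadget from Lemma~\ref{lem:clean}, and call this gadget $H$. We
name the elements of $q$ and of $r$ by $0$ and $1$, so that $H$ forbids $(1,1)$.
Since $q\equiv\ov q$, there is a chain of links leading from $q$ to $\ov q$, and we
may assume that consecutive pairs in it are different. Each link is the support of
a gadget whose matrix has positive diagonal entries and a zero off the diagonal,
and so has positive determinant. Join these gadgets in series, and list the columns
in the order $q$ instead of $\ov q$. We obtain a matrix $B$ on $q\times q$ with
$\det B<0$.

Two copies of $H$ that share their second terminal give the matrix $J=\mat2111$ on
$q\times q$. The matrix $JBJ$ has positive entries and negative determinant. Its
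entrywise product $A$ with its transpose has both these properties and is
symmetric. Set
$$
E=\mat1011A\mat1101.
$$
Thus $E(i,j)$ is the sum of $A(i',j')$ over $i'\le i$ and $j'\le j$. We have
$\det E=\det A<0$, so $\theta>1$. Also $\gamma>\beta$, so $\beta/\alpha>\theta$ and
$\tau>1$. Let $m\ge1$ be the largest integer with $2^m-1\le\tau$. Then
(\ref{equ:tuning}) holds with $w_0=2^m-1$, $w_1=1$ and $\kappa=3$.

For each vertex $v$ of $G$ introduce a set $X_v$ of $3k$ variables restricted to
$q$ and a set $Y_v$ of $m$ variables restricted to $r$. Attach $H$ to every member
of $X_v\times Y_v$. For each edge $uv$ attach $k$ copies of the gadget for $A$
between $X_u$ and $X_v$, in such a way that every variable of every $X_v$ is used
exactly once.

Put $\sigma(v)=1$ if all variables of $Y_v$ are $0$. In this case the copies of $H$
leave $X_v$ unconstrained. Put $\sigma(v)=0$ for the other $2^m-1$ assignments of
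$Y_v$, each of which forces all of $X_v$ to be $0$. Summing over the variables of
the sets $X_v$, we see that every copy of $A$ on an edge $uv$ contributes
$E(\sigma(u),\sigma(v))$. This gives (\ref{equ:spin}).

\smallskip
{\sc Case 2.} Some pair, with elements named $0$ and $1$, is affine and split.
\smallskip

Take a gadget for the relation that shows the pair to be split. Restrict its first
terminal once to $\{a,b\}$ and once to $\{a,b,c\}$, and keep only the second
terminal. We get two unary count functions that are positive on $\{0,1\}$. They
agree at one of the two values and differ at the other. So one of them, $U$, has
$U(0)\ne U(1)$.

Let $F(x,y,z)$ be a count function whose support is the parity relation. Pinning
$z$ to $1$ gives a gadget that forces $x\ne y$. If we attach sufficiently many
copies of $U$ to $y$, we obtain a unary gadget on $x$ with the preference opposite
to that of $U$. So there are unary gadgets $U^+,U^-$, positive on $\{0,1\}$, whose
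ratios $\rho^\pm=U^\pm(1)/U^\pm(0)$ satisfy $\rho^-<1<\rho^+$.

Now attach $\ell$ copies of $U^+$ to the terminal $z$ of $F$, and keep $x,y$ as
terminals. The resulting matrix is positive, and for large $\ell$ its determinant
is negative, because $z=1$ exactly when $x\ne y$. Let $E$ be its entrywise product
with its transpose, and let $\kappa=\max(\rho^+,1/\rho^-)$. A suitable number of
copies of $U^+$ or of $U^-$ gives a unary count function with values $w_0,w_1$ that
satisfy (\ref{equ:tuning}). Attach it to every vertex of $G$, and attach $k$ copies
of the gadget for $E$ to every edge. This again gives (\ref{equ:spin}).
\end{proof}

\subsection{Rigid pairs}\label{sec:rigid}

Throughout this subsection $\{0,1\}$ denotes a rigid two-element subset of $D$, and
$S\sse D^V$ is a solution set with $\pr_xS=\{0,1\}$ for some variable $x$. We write
$S_i$ for the set of solutions with $x=i$.

\begin{lemma}\label{lem:support}
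For every $U\sse V$, the sets $\pr_US_0$ and $\pr_US_1$ are equal or disjoint.
\end{lemma}

\begin{proof}
Otherwise some tuple $\bu$ belongs to both sets and some tuple $\bv$ belongs to
exactly one. Choose such $\bu,\bv$ at the least possible distance, and restrict
each $y\in U$ to $\{\bu[y],\bv[y]\}$. Suppose that a third tuple $\bw\in\pr_US$
survives. It is closer to each of $\bu,\bv$ than they are to each other. If it
belongs to both sets it can replace $\bu$, and otherwise it can replace $\bv$. This
is impossible, so only $\bu$ and $\bv$ survive.

Take $y\in U$ with $\bu[y]\ne\bv[y]$. The projection of the restricted solution set
onto $x,y$ has exactly three elements. Hence $\{0,1\}$ is directed, a
contradiction.
\end{proof}

\begin{lemma}\label{lem:not-split}
If $\{0,1\}$ is not split, then $|S_0|=|S_1|$.
\end{lemma}

\begin{proof}
Take a counterexample with $|S|$ as small as possible, say with
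$|S_1|>|S_0|\ge1$. Two members of $S_1$ take different values $b,c$ at some
variable $z$. Suppose that $\pr_zS_0=\pr_zS_1$. Pinning $z$ to each of its values
partitions $S$ into smaller solution sets, and $x$ takes both values in each of
them. By minimality it takes them equally often in each, and so $|S_0|=|S_1|$.

Therefore $\pr_zS_0$ and $\pr_zS_1$ are disjoint, by Lemma~\ref{lem:support}.
Choose $a\in\pr_zS_0$ and restrict $z$ to $\{a,b,c\}$. The projection onto $z,x$
becomes $\{(a,0),(b,1),(c,1)\}$, so $\{0,1\}$ is split, a contradiction.
\end{proof}

\begin{lemma}\label{lem:not-affine}
Suppose that $\{0,1\}$ is not affine, and let
$Y=\{y\in V\mid\pr_yS_0\cap\pr_yS_1=\varnothing\}$. Then there is a set
$T\sse D^{V-Y}$ such that $S_i=\pr_YS_i\times T$ for $i=0,1$.
\end{lemma}

\begin{proof}
We first show that every $\bs\in S_0$ agrees outside $Y$ with some member of $S_1$.
Let $\bt\in S_1$ be nearest to $\bs$, and let $\Delta$ be the set of variables
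where they differ. Suppose that there is $y\in\Delta-Y$. By Lemma~\ref{lem:support}
we have $\pr_yS_0=\pr_yS_1$, so some $\bt'\in S_1$ has $\bt'[y]=\bs[y]$. Choose
$\bt'$ so that it differs from $\bs$ in as few places outside $\Delta$ as possible.
There is at least one such place $z$, since otherwise $\bt'$ would be nearer to
$\bs$ than $\bt$ is.

Restrict $y$ to $\{\bs[y],\bt[y]\}$, and restrict every $u\notin\Delta$ to
$\{\bs[u],\bt'[u]\}$. Let $Q$ be the projection of the result onto $x,y,z$. Name
the two values of $y$, and those of $z$, by $0$ and $1$, with $0$ the value taken
by $\bs$. The solutions $\bs,\bt,\bt'$ survive, so $Q$ contains $000$, $110$ and
$101$. By the choice of $\bt'$ it does not contain $100$. We determine the other
four triples, using the fact that a rigid set takes part in no strict link.
\begin{itemize}
\item Pinning $z=0$ gives a relation on $x,y$ that contains $00$ and $11$ but not
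$10$. It must be $\{00,11\}$. So $010\notin Q$, and the two values of $y$ form a
rigid set.
\item In the same way, pinning $y=0$ gives the relation $\{00,11\}$ on $x,z$. So
$001\notin Q$.
\item Pinning $x=1$ gives a relation on $y,z$ that contains $10$ and $01$ but not
$00$. So $111\notin Q$.
\item The projection of $Q$ onto $y,z$ contains $00$, $10$ and $01$. It must then
contain $11$, so $011\in Q$.
\end{itemize}
Thus $Q$ is the parity relation. The first two items provide definable bijections
from the values of $y$ and of $z$ to those of $x$. Composing $Q$ with them shows
that $\{0,1\}$ is affine, a contradiction. Hence $\Delta\sse Y$.

The same argument applies with $0$ and $1$ interchanged. So $S_0$ and $S_1$ have
the same projection $T$ onto $V-Y$.

Now let $\bt\in S_1$ and $\bv\in T$ be arbitrary. Choose $\bs,\bs'\in S_0$ such
that, outside $Y$, the tuple $\bs$ agrees with $\bt$ and the tuple $\bs'$ equals
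$\bv$. Restrict every $y\in Y$ to $\{\bs[y],\bs'[y],\bt[y]\}$, and call the result
$S^*$. By the definition of $Y$, all members of $S^*_1$ agree with $\bt$ on $Y$.
The projections of $S^*_0$ and $S^*_1$ onto $V-Y$ intersect, because of $\bs$ and
$\bt$. By Lemma~\ref{lem:support} they are equal, so both contain $\bv$. Therefore
the tuple that equals $\bt$ on $Y$ and $\bv$ elsewhere is a solution. This proves
that $S_1=\pr_YS_1\times T$, and the case of $S_0$ is symmetric.
\end{proof}

\subsection{Directed pairs}\label{sec:directed}

In this subsection we assume that no pair is twisted. Reversal then matches each
$\equiv$-class of directed pairs with a different class. Choose one class from each
such couple, and write $a<b$ if $(a,b)$ belongs to a chosen class. For each rigid
set $\{a,b\}$ declare one of $a<b$ and $b<a$ arbitrarily. The relation $<$ is a
tournament on $D$, which need not be transitive. Let $a\sqcap b$ and $a\sqcup b$ be
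the smaller and the larger of $a$ and $b$, with $a\sqcap a=a\sqcup a=a$. The
operation
$$
((a\sqcap b)\sqcup(b\sqcap c))\sqcup(a\sqcap c)
$$
is a majority operation. So Theorem~\ref{the:known-csp}(3) applies to relations
that are invariant under $\sqcap$ and $\sqcup$. All unary relations are among them.

\begin{lemma}\label{lem:closure}
Let $S$ be a solution set such that, for every variable $x$, all two-element
subsets of $\pr_xS$ are directed. Then $S$ is invariant under $\sqcap$ and
$\sqcup$.
\end{lemma}

\begin{proof}
By symmetry it is enough to consider $\sqcap$. Suppose that $\bs,\bt\in S$ and
$\bs\sqcap\bt\notin S$, with $\bs,\bt$ at the least possible distance. Restrict
every variable $x$ to $\{\bs[x],\bt[x]\}$. Where these two values differ, name them
$0<1$. We are now working in a Boolean cube with bottom $\bs\sqcap\bt$ and top
$\bs\sqcup\bt$.

Suppose that a solution $\bw$ other than $\bs$, $\bt$ and $\bs\sqcup\bt$ survives.
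It is closer to each of $\bs,\bt$ than they are to each other, so $\bs\sqcap\bw$
and $\bt\sqcap\bw$ belong to $S$. As $\bw$ is not the top of the cube, these two
tuples are also closer to each other than $\bs$ and $\bt$ are. Hence their meet
belongs to $S$. But their meet is $\bs\sqcap\bt$. So there is no such $\bw$.

Neither $\bs$ nor $\bt$ is the bottom. Thus there are variables $x,y$ on which
$\bs$ takes the values $(1,0)$ and $\bt$ takes the values $(0,1)$. The projection
of the restricted solution set onto $x,y$ contains $10$ and $01$ but not $00$. It
links the pair $(0,1)$ of values of $x$ with the pair $(1,0)$ of values of $y$. The
first lies in a chosen class and the second does not, a contradiction.
\end{proof}

Elements $a,b,c$ with $a<b<c<a$ form a \emph{cyclic triple}. For a binary relation
$R$ we write $R(a)=\{d\mid(a,d)\in R\}$.

\begin{lemma}\label{lem:triple}
Let $R$ be a binary relation invariant under $\sqcap$ and $\sqcup$. Let $a<b<c<a$,
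and suppose that $R(a),R(b),R(c)$ are nonempty. Then either these three sets are
equal, or they are pairwise disjoint and $a'<b'<c'<a'$ for all $a'\in R(a)$,
$b'\in R(b)$, $c'\in R(c)$.
\end{lemma}

\begin{proof}
Invariance gives the following rule:
\begin{equation}\label{equ:rule}
\text{if $u<v$, \ $u'\in R(u)$, \ $v'\in R(v)$ and $v'<u'$, \ then }
u',v'\in R(u)\cap R(v).
\end{equation}
We claim that an element $e$ of two of the sets belongs to the third. By cyclic
symmetry assume $e\in R(a)\cap R(b)$, and take $c'\in R(c)$. If $c'=e$, we are
done. If $c'<e$, apply (\ref{equ:rule}) to $b<c$. If $e<c'$, apply it to $c<a$. In
both cases $e\in R(c)$.

Suppose that such an $e$ exists, and let $a'\in R(a)-\{e\}$. If $e<a'$, then
(\ref{equ:rule}) applied to $a<b$ gives $a'\in R(b)$. If $a'<e$, then
(\ref{equ:rule}) applied to $c<a$ gives $a'\in R(c)$. By the claim, $a'$ belongs to
all three sets. By cyclic symmetry the sets are equal.

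If no such $e$ exists, the sets are pairwise disjoint. Then (\ref{equ:rule})
excludes each of $b'<a'$, $c'<b'$ and $a'<c'$.
\end{proof}

A \emph{tournament instance} consists of variables $x$ with lists $A_x\sse D$,
binary constraints whose relations are invariant under $\sqcap$ and $\sqcup$, and
positive integer weights $w_x(a)$ for $a\in A_x$, written in binary. Its
\emph{value} is $Z=\sum_\bs\prod_xw_x(\bs[x])$, where the sum is over all
solutions.

\begin{prop}\label{pro:tournament}
Computing the value of a tournament instance is AP-reducible to $\BIS$.
\end{prop}

\begin{proof}
We use induction on the largest size $k$ of a list. Let the instance have $n$
variables and solution set $S$. By Theorem~\ref{the:known-csp}(3) we can test
whether $S$ is empty, and otherwise compute the projections $\pr_xS$ and
$S_{xy}=\pr_{x,y}S$. We replace the lists and the constraints by these projections,
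which does not change $S$. Here $S_{xx}$ is the equality relation on $A_x$.

\smallskip
{\sc Case 1.} No list contains a cyclic triple. This includes the case $k\le2$.
\smallskip

Every list is then a chain, and $S$ is a sublattice of the product of these chains.
For every $x$ and every $a\in A_x$ other than the least element, introduce a
Boolean variable $\xi_{x,a}$ that is true when $\bs[x]\ge a$. This maps $S$
bijectively onto a sublattice $L$ of a Boolean cube. Since $A_x=\pr_xS$, the
lattice $L$ contains the all-zero and the all-one tuples.

Such a lattice is the solution set of the implications $\xi\to\xi'$ that hold on
it. Indeed, let $\bu$ satisfy these implications. For each variable $\xi$ true in
$\bu$, the least member of $L$ in which $\xi$ is true lies below $\bu$, and $\bu$
is the join of these members. The implications can be read off the relations
$S_{xy}$.

Give $\xi_{x,a}$ the weight $w_x(a)$ when it is true and $w_x(a^-)$ when it is
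false, where $a^-$ is the predecessor of $a$ in $A_x$. For a fixed $x$, the product
of these weights is $w_x(\bs[x])$ times a known constant. It remains to express the
weights by implications. For every $m\ge1$ there is a system $Q_m$ of implications
with $O(\log m)$ variables and exactly $m$ solutions. The system $Q_1$ is empty,
adding a free variable doubles the number of solutions, and adding a variable
implied by all the others increases it by one. If every variable of a fresh copy of
$Q_m$ is made to imply $\xi$, we get a factor $m$ when $\xi$ is true and a factor
$1$ when it is false. Reversing these added implications gives the opposite effect.
So $Z$ is a known rational multiple of the number of solutions of a system of
implications of polynomial size, and Theorem~\ref{the:known-counting}(1) applies.

\smallskip
{\sc Case 2.} Some list $A_x$ contains a cyclic triple $a<b<c<a$.
\smallskip

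Let $Z_a$ and $Z_b$ be the total weights of the solutions with $x=a$ and with
$x=b$. If we delete $b$ from $A_x$ and multiply $w_x(a)$ by $1+Z_b/Z_a$, the value
of the instance does not change. We show that the ratio $Z_b/Z_a$ can be found from
instances with smaller lists.

Let $Y$ be the set of variables $y$ for which $S_{xy}(a),S_{xy}(b),S_{xy}(c)$ are
pairwise disjoint. Then $x\in Y$. By Lemma~\ref{lem:triple}, for $z\notin Y$ the
three sets $S_{xz}(a),S_{xz}(b),S_{xz}(c)$ are equal. Let $y\in Y$, $z\notin Y$,
$a'\in S_{xy}(a)$ and $e\in S_{xz}(a)$. We claim that $(a',e)\in S_{yz}$. There are
solutions with $x=b$, $z=e$ and with $x=c$, $z=e$. Let $b'$ and $c'$ be their
values at $y$. By Lemma~\ref{lem:triple}, $a',b',c'$ is a cyclic triple. Since
$e\in S_{yz}(b')\cap S_{yz}(c')$, the same lemma applied to $S_{yz}$ gives
$e\in S_{yz}(a')$. The claim also holds with $b$ in place of $a$, by cyclic
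symmetry.

Thus, once $x$ is pinned to $a$ or to $b$, the constraints between $Y$ and its
complement are redundant. The part of the instance outside $Y$ is the same in both
cases, and has positive value. Hence $Z_b/Z_a$ is the ratio of the values of two
tournament instances on $Y$, with lists $S_{xy}(b)$ and $S_{xy}(a)$ respectively.
These lists have at most $k-2$ elements, so the induction hypothesis applies.

\smallskip
The algorithm performs the deletion of Case~2 and recomputes the projections until
Case~1 applies. There are at most $n|D|$ deletions. Let $\delta=\ve/(3n|D|+1)$, and
make all calls with error $\delta$. At the start, multiply all weights by
$\lceil1/\delta\rceil$, which changes $Z$ by a known factor. After each deletion,
round the new weight up to an integer. A deletion then changes the value by a
factor of at most $e^{3\delta}$, so the total error is at most $\ve$. No weight of a
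feasible value exceeds the current value of the instance, which is at most $e$
times the value after the initial scaling. So all weights have polynomial length.
Finally, there are $O(n)$ recursive calls at each level, and the depth of the
recursion is at most $|D|$. The running time is therefore polynomial.
\end{proof}

\subsection{The counting algorithm}\label{sec:algorithm}

\begin{lemma}\label{lem:decision}
If no pair is twisted, then $\CSP(\Gm)$ is solvable in polynomial time.
\end{lemma}

\begin{proof}
Suppose that the condition of Theorem~\ref{the:known-csp}(2) fails for a set $B$.
The polymorphisms of $\Gm$ preserve $B$ and both of its elements. By Post's
classification \cite{Post}, they all act on $B$ as projections. By
Theorem~\ref{the:known-csp}(1), every nonempty relation on $B$ is then definable.
This includes the implication and the disequality, so $B$ is twisted.
\end{proof}

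\begin{prop}\label{pro:easy}
Suppose that no pair is twisted and no pair is both affine and split. Then
$\NCSP(\Gm)\le_\AP\BIS$. If in addition all pairs are rigid, then $\NCSP(\Gm)$ is
solvable exactly in polynomial time.
\end{prop}

\begin{proof}
Let the instance have variables $x_1,\ldots,x_n$ and solution set $S$. By
Lemma~\ref{lem:decision} and pinning, we can find a solution if there is one, and
compute the projections onto one or two variables. The same holds for any
restriction of $S$. We assume that $S$ is nonempty, and use induction on
$k=\max_t|\pr_{x_t}S|$. If $k=1$, then $|S|=1$. Let $k\ge2$.

For $\bu\in D^t$, let $F_t(\bu)$ be the number of solutions that begin with $\bu$.
Thus $F_0=|S|$, and $F_n$ is the indicator function of $S$. Call distinct
$b,b'\in D$ \emph{neighbours at $t$} if $\{b,b'\}$ is rigid and there is
$\bu\in D^{t-1}$ such that $F_t(\bu,b)$ and $F_t(\bu,b')$ are both positive. The
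latter condition can be tested by solving two copies of the instance that share the
variables $x_1,\ldots,x_{t-1}$.

\smallskip
{\sc Step 1.} If $b,b'$ are neighbours at $t$, then there is $\rho>0$ such that
\begin{equation}\label{equ:proportional}
F_t(\bu,b')=\rho\,F_t(\bu,b)\qquad\text{for all }\bu\in D^{t-1}.
\end{equation}
Moreover, either $\rho=1$, or $\rho$ is the ratio of the numbers of solutions of
two instances with a smaller value of $k$, which we can construct.
\smallskip

Restrict $x_t$ to $\{b,b'\}$, and let $S_b,S_{b'}$ be the two parts of the result.
Suppose first that $\{b,b'\}$ is not split. By Lemma~\ref{lem:support}, applied
with $U=\{x_1,\ldots,x_{t-1}\}$, the functions $F_t(\cdot,b)$ and $F_t(\cdot,b')$
have the same support. For $\bu$ in this support, pin the first $t-1$ variables to
$\bu$ and apply Lemma~\ref{lem:not-split}. We get (\ref{equ:proportional}) with
$\rho=1$.

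Suppose now that $\{b,b'\}$ is split. Then it is not affine, so
Lemma~\ref{lem:not-affine} gives $S_b=P_b\times T$ and $S_{b'}=P_{b'}\times T$,
where $P_b,P_{b'}\sse D^Y$. The set $Y$ contains none of $x_1,\ldots,x_{t-1}$,
because some member of $S_b$ agrees on these variables with some member of
$S_{b'}$. Hence (\ref{equ:proportional}) holds with $\rho=|P_{b'}|/|P_b|$. We can
compute $Y$ and a tuple of $T$. Pin the variables outside $Y$ according to this
tuple, and pin $x_t$ to $b$. The resulting instance has $|P_b|$ solutions. In it,
each $y\in Y$ takes only values from $\pr_yS_b$, which is a proper subset of
$\pr_yS$. So this instance has a smaller value of $k$. The same applies to $b'$.

\smallskip
{\sc Step 2.} Removing the rigid choices.
\smallskip

For each $t$, consider the graph of the neighbour relation at $t$ on the vertex set
$\pr_{x_t}S$. Let $L_t$ contain one vertex from each connected component. If $b$
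lies in the component of $r\in L_t$, then
$F_t(\cdot,b)=\rho_t(b)F_t(\cdot,r)$. Here $\rho_t(b)$ is the product of the ratios
from Step~1 along a path from $r$ to $b$, which has fewer than $|D|$ edges. Let
$W_t(r)$ be the sum of $\rho_t(b)$ over the component of $r$. Then
$$
F_{t-1}(\bu)=\sum_{b\in D}F_t(\bu,b)=\sum_{r\in L_t}W_t(r)\,F_t(\bu,r).
$$
Applying this for $t=1,\ldots,n$, we obtain
\begin{equation}\label{equ:reduced}
|S|=\sum_{\bs\in S'}\ \prod_{t=1}^nW_t(\bs[x_t]),\qquad\text{where }
S'=S\cap(L_1\times\cdots\times L_n).
\end{equation}
In particular, $S'$ is a nonempty solution set.

\smallskip
{\sc Step 3.} For every $t$, all two-element subsets of $\pr_{x_t}S'$ are directed.
\smallskip

Suppose that $\{b,b'\}\sse\pr_{x_t}S'$ is rigid. Choose $\bs,\bs'\in S'$ with
$\bs[x_t]=b$ and $\bs'[x_t]=b'$ so that the first index $j$ at which they differ is
as large as possible. Then $j\le t$. The values $c=\bs[x_j]$ and $c'=\bs'[x_j]$ are
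distinct members of $L_j$, so they are not neighbours at $j$. Since they extend the
same prefix, $\{c,c'\}$ must be directed. In particular $j<t$.

In $S'$, pin $x_1,\ldots,x_{j-1}$ to the common prefix, restrict $x_j$ to
$\{c,c'\}$, and restrict $x_t$ to $\{b,b'\}$. By the choice of $j$, two remaining
solutions that agree at $x_j$ also agree at $x_t$. So the projection onto $x_j,x_t$
is $\{(c,b),(c',b')\}$. This links a directed pair with a rigid one, a
contradiction.

\smallskip
{\sc Step 4.} Evaluating (\ref{equ:reduced}).
\smallskip

By Step~3 and Lemma~\ref{lem:closure}, the set $S'$ is invariant under $\sqcap$ and
$\sqcup$. By Theorem~\ref{the:known-csp}(3) it is defined by its unary and binary
projections, which are invariant as well and which we can compute. So, after
clearing the denominators of the weights, (\ref{equ:reduced}) is a known multiple
of the value of a tournament instance.

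Let $\delta=\ve/(2n|D|+1)$. Estimate the ratios of Step~1 by recursive calls with
error $\delta$. Each $W_t(r)$ is then known within a factor $e^{2|D|\delta}$, and so
each term of (\ref{equ:reduced}) is known within a factor $e^{2n|D|\delta}$. Apply
Proposition~\ref{pro:tournament} with error $\delta$. The total error is at most
$\ve$. There are $O(n)$ recursive calls at each level, and the depth of the
recursion is at most $|D|$. Hence this is an AP-reduction to $\BIS$.

If all pairs are rigid, then Step~3 shows that $S'$ has a single element. The sum
(\ref{equ:reduced}) has one term, no oracle is needed, and the same recursion
computes $|S|$ exactly in polynomial time.
\end{proof}

Theorem~\ref{the:main} now follows. Part~(1) is Proposition~\ref{pro:sat-hard}
together with Theorem~\ref{the:known-counting}(3). Part~(2) combines
Propositions~\ref{pro:bis-hard} and~\ref{pro:easy}. Part~(3) is the second
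statement of Proposition~\ref{pro:easy}.

\section{Conclusion}

The conditions in Theorem~\ref{the:main} mention only whether certain relations with
at most four tuples are definable, and there are finitely many such relations to
examine. Together with Theorem~\ref{the:known-csp}(1), this gives the following.

\begin{corollary}\label{cor:galois}
If $\Gm$ is conservative and $R\in\dang\Gm$, then
$\NCSP(\Gm\cup\{R\})=_\AP\NCSP(\Gm)$. The case of Theorem~\ref{the:main} that
applies to $\Gm$ is determined by the polymorphisms of $\Gm$ of arity at most four,
and can be computed from $\Gm$.
\end{corollary}

So for conservative languages the Galois correspondence that controls approximate
counting is the classical one. Max-implementation extends the reach of the
classification. If every nonempty unary relation has a max-implementation by $\Gm$,
then adding these relations does not change the approximation complexity
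\cite[Theorem~2]{BH}, and Theorem~\ref{the:main} determines that complexity. The
theorem also classifies the approximate counting of list homomorphisms to every
fixed digraph, and to every fixed edge-coloured graph or hypergraph.

We do not settle the complexity of $\BIS$ itself, but progress on it carries over
to the whole middle class. Liu and Yin \cite[Theorem~1.2]{LY} recently considered
positive log-supermodular functions on $\{0,1\}^d$ whose values are rational, have
at most $B$ bits, and are computable in polynomial time. They approximate the sum
of such a function in randomized time
$\exp(O(d^{1/3}\log^{2/3}d\,\log^{2/3}(d+B)))\cdot{\rm poly}(d,B,1/\ve)$.

\begin{corollary}
In case {\rm(2)} of Theorem~\ref{the:main}, for every fixed $\ve$, the number of
solutions of an instance with $n$ variables can be approximated within a factor
$e^\ve$ in randomized time $\exp(O(n^{1/3}\log^{4/3}n))$.
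\end{corollary}

\begin{proof}
Our algorithm uses its oracle only in Case~1 of Proposition~\ref{pro:tournament}.
There it needs the total weight of a system of implications on at most $|D|n$
variables, with unary weights of polynomial length and an inverse polynomial error.
Instead of forbidding a violated implication, give it a weight $2^{-b}$. For a
suitable polynomial $b$ this changes the total weight negligibly, and the weight
function becomes positive and log-supermodular. Apply the algorithm of \cite{LY} to
each of the polynomially many calls.
\end{proof}

Lemma~\ref{lem:clean} depends on the constraints being relations. The example of
the matrix $\mat2110$ shows that a weighted constraint with the support of a hard
relation can be easy. A classification of weighted languages with lists must
therefore take phase transitions into account.

\begin{problem}
Classify the approximation complexity of weighted languages in which all unary
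relations, but not necessarily any other unary functions, are available.
\end{problem}

\end{document}
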